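\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\unr}{\operatorname{unr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newtheorem*{thmn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
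\newtheorem{cor}[thm]{Corollary}

\title{A modularity lifting theorem in partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Fontaine--Mazur conjecture in partial weight one for
potentially crystalline representations over totally real fields, under the
Taylor--Wiles hypotheses and for $p\geq 7$. No ordinarity or
distinguishedness is assumed, and $p$ may be arbitrarily ramified.
\end{abstract}
\maketitle

\section{Introduction}
Buzzard and Taylor \cite{BT} showed how to prove modularity lifting theorems
in weight one by gluing overconvergent eigenforms. Their method was carried
over to Hilbert modular forms of parallel weight one by Kassaei \cite{Kas}
when $p$ is unramified, and by Pilloni--Stroh \cite{PS} and Sasaki \cite{Sas}
in general. When all the weights are at least two, Jiang \cite{Jia} has
recently proved a general classicality theorem for de Rham eigensystems in
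completed cohomology. These results leave out partial weight one, where the
Hodge--Tate weights are equal at some embeddings and distinct at others. We
prove:

\begin{thmn}
Let $p\geq7$, let $F$ be a totally real field, and let
$\rho:G_F\to\GL_2(\overline{\Q}_p)$ be continuous and unramified almost
everywhere. Assume the following.
\begin{enumerate}
\item $\rho$ is potentially crystalline above $p$, and its two
$\tau$-Hodge--Tate weights are equal for at least one
$\tau:F\to\overline{\Q}_p$.
\item $\rhobar$ is modular.
\item $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible.
\end{enumerate}
Then $\rho$ is associated to a cuspidal Hilbert eigenform of weight
$(k_\tau)$, where $k_\tau-1$ is the difference of the $\tau$-Hodge--Tate
weights.
\end{thmn}

Without (2), a totally odd $\rho$ is still potentially modular (Corollary
\ref{pot}). We do not treat potentially semistable representations with
non-zero monodromy.

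The plan is that of \cite{BT}: we attach an overconvergent form to each
refinement of $\rho$, and glue. For $p$ unramified and distinct Frobenius
eigenvalues, Newton \cite{New} used Kassaei's gluing theorem in partial weight
one, starting from a representation already known to be modular. The
refinements need not be ordinary, so Hida theory does not supply the forms.
We find them on the patched eigenvariety of Breuil--Hellmann--Schraen
\cite{BHS1}.

This needs two local results. The first connects a crystalline representation,
after base change, to a sum of characters. The idea of connecting points by
rational curves after a base change is taken from the work of Kisin
\cite{Kis09} and Gee \cite{Gee} on finite flat models; see \cite{BLL} for the
cases previously known. The second says that the trianguline variety is
Cohen--Macaulay at the points we need. It lets us treat equal Frobenius
eigenvalues by means of generalised eigenforms, as is done in parallel weight
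one in \cite{PS}. Finally, we prove a gluing theorem for all weights and all
ramification, by a further connectedness argument along curves.

Throughout, $E$ is a finite extension of $\Q_p$, enlarged whenever necessary.
The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and
uniformisers correspond to geometric Frobenius elements.

\section{Connected components}\label{local}
Let $K/\Q_p$ have degree $d$, and let $\tau$ run over the embeddings $K\to E$.
Fix a two-dimensional residual representation $\rbar$ of $G_K$, and let $\fX$
be the rigid generic fibre of its framed deformation ring. The crystalline
locus of given weights in $\fX$ is smooth, and is smooth over the stack of
filtered $\varphi$-modules (\cite[\S3.3]{Kis08}; see also \cite[\S2.2]{BHS2}).
Consequently:
\begin{itemize}
\item[$(*)$] any sufficiently small perturbation of the Frobenius and
filtration of $D_{\mathrm{cris}}(r)$ comes from a point near $r$, on the same
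component of the crystalline locus.
\end{itemize}
Recall from \cite[\S1.4]{BLGGT} that $r$ is \emph{potentially diagonalisable}
if, over some finite extension of $K$, it lies on the same crystalline
component as a sum of characters. This is independent of the choice of
lattice, and holds for reducible two-dimensional crystalline $r$
\cite[Lemmas 1.4.1, 1.4.3]{BLGGT}.

Let $X$ be the Fargues--Fontaine curve attached to $\C_p^\flat$ and $E$. We use
the following facts from \cite{FF}. Line bundles on $X$ are classified by their
degree, and those of degree $\geq0$ have no $H^1$. We have $H^0(\cO_X)=E$, and
a bundle of degree $0$ with no $H^1$ is trivial. Global sections of coherent
sheaves form $E$-Banach spaces. The residue field $C_x$ of a closed point is
an untilt of $\C_p^\flat$, so it has value group $p^\Q$ and residue field
$\overline{\mathbb{F}}_p$. A filtered $\varphi$-module is admissible if and only
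if its associated bundle is trivial, and the global sections then give the
crystalline representation.

\begin{prop}\label{pd}
A crystalline representation $r:G_K\to\GL_2(E)$ with distinct
$\tau$-Hodge--Tate weights for every $\tau$ is potentially diagonalisable.
\end{prop}
\begin{proof}
After a twist, the weights are $\{0,g_\tau\}$ with $g_\tau>0$. By $(*)$ we may
assume that $D_{\mathrm{cris}}(r)=D_1\oplus D_2$ as a $\varphi$-module, with
filtration transverse to both summands. Let $L_i$ be the equivariant line
bundle attached to $D_i$, numbered so that $n=\deg L_1\geq m=\deg L_2$. Choose
bases $e_i$ of $D_{i,K}$.

The points of $X$ above $\infty$ are indexed by the embeddings
$\sigma:E\to\overline K$. Put $g_\sigma=g_{\sigma^{-1}|_K}$ and
$\Delta=\sum g_\sigma\infty_\sigma$. Our bases identify
\[
Q:=H^0(L_1L_2^{-1}|_\Delta)
=\prod_\sigma B_{\mathrm{dR}}^+/\mathrm{Fil}^{g_\sigma}.
\]
As $\overline K$ is dense in $B_{\mathrm{dR}}^+$ \cite{Col}, the subring
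$\overline K\otimes_{\Q_p}E$ is dense in $Q$. For $\lambda\in Q$, let
$\cV_\lambda$ be the kernel of
\[
\Phi_\lambda:L_1\oplus L_2\to L_1|_\Delta,\qquad(s_1,s_2)\mapsto s_1-\lambda s_2.
\]
This is an extension of $L_2$ by $L_1(-\Delta)$, whose class is the image of
$\lambda$ under the connecting map $Q\to H^1(L_1L_2^{-1}(-\Delta))$. If
$\lambda\in K'\otimes E$ with $K'/K$ finite, then $\cV_\lambda$ is the bundle
of the filtered $\varphi$-module $D(\lambda)$ over $K'$ in which
$\mathrm{Fil}^0$ is spanned by $\lambda e_1+e_2$.

We have $D_{\mathrm{cris}}(r)=D(\lambda_0)$ for some $\lambda_0$. Since
$\cV_{\lambda_0}$ is trivial, $\deg\Delta=m+n$ and $m\geq0$. If $m=0$ then $r$
is reducible, so assume that $m>0$.

Choose $K_1/K$ of degree $m+n$. For each $\tau$, put $\mathrm{Fil}^0=D_2$ at $n$
of the embeddings of $K_1$ extending $\tau$, and $\mathrm{Fil}^0=D_1$ at the
other $m$. (This may require enlarging $E$, which multiplies all degrees by the
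same factor.) Both summands are now admissible, so we have a sum of
crystalline characters of $G_{K_1}$. By $(*)$, its component contains an
admissible $D(\lambda_1)$ with $\lambda_1\in K_1\otimes E$. It suffices to join
$D(\lambda_0)$ to $D(\lambda_1)$ over a finite extension of $K_1$. We first
construct a path without regard to the Galois action.

Fix an isomorphism $L_1(-\Delta)\cong L_2^{-1}$. For $i=0,1$ and a suitable
basis of $\cV_{\lambda_i}$, the extension takes the form
\begin{equation}\label{koszul}
0\to L_2^{-1}\xrightarrow{(-b_i,\,a_i)}\cO_X^2
\xrightarrow{(a_i,\,b_i)}L_2\to0,
\end{equation}
where $a_i,b_i\in H^0(L_2)$ have no common zero. As $m>0$, none of these
sections is zero. Replacing $b_1$ by $a_1+b_1$ if necessary, we may assume that
$w=a_0b_1-a_1b_0\neq0$. Put
\[
(a,b)=(1-T)(a_0,b_0)+T(a_1,b_1),
\]
so that $a(b_1-b_0)-b(a_1-a_0)=w$. At each of the finitely many zeros $x$ of
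$w$, we have
\[
(a,b)(x)=(1-T+\mu_xT)\cdot(a_0,b_0)(x)\quad\text{for some }\mu_x\in C_x^\times.
\]
The root of $1-T+\mu_xT$, if there is one, defines a point of the Berkovich
line over $E$ other than $0$ and $1$. This point is not of type 2 or 3, in view
of the residue field and value group of $C_x$. So it is not on the arc from
$0$ to $1$. Choose a connected affinoid $\Sp A$ in the line which contains this
arc and none of these points. Then $1-T+\mu_xT$ is a unit of $C_x\hot_EA$ for
every $x$.

Let $\cO_A$ be the quasi-coherent $\cO_X$-algebra associated to
$\bigoplus_jH^0(\cO(j))\hot_EA$. The functor $-\hot A$ preserves exact
sequences of Banach spaces. Applying it to the sequences
$0\to H^0(L)\to H^0(L(Z))\to H^0(L(Z)|_Z)\to0$, we find that for a line bundle
$L$ of degree $\geq0$ and an effective divisor $Z$,
\begin{gather*}
H^0(L\otimes\cO_A)=H^0(L)\hot A,\qquad H^1(L\otimes\cO_A)=0,\\
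H^0(L|_Z\otimes\cO_A)=H^0(L|_Z)\hot A.
\end{gather*}
The cokernel of $(a,b):\cO_A^2\to L_2\otimes\cO_A$ is killed by $w$ and has
zero fibre at each zero of $w$, so it vanishes. Thus $(a,b)$ defines an
extension like \eqref{koszul} over $\cO_A$. Since $n\geq m$, its class lifts to
some $\lambda\in Q\hot A$. The differences $\lambda(i)-\lambda_i$ are killed by
the connecting map, so after subtracting a linear polynomial in $T$ we have
$\lambda(i)=\lambda_i$ for $i=0,1$. As $\cV_\lambda\cong\cO_A^2$, the map
\[
\Phi_\lambda:H^0(L_1\oplus L_2)\hot A\to H^0(L_1|_\Delta)\hot A
\]
is surjective, with kernel free of rank $2$. Its target is orthonormalisable,
so it has a continuous $A$-linear section. Hence $\Phi_{\lambda'}$ is also a
split surjection with kernel free of rank $2$, for every $\lambda'$ close
enough to $\lambda$.

By density we can take $\lambda'\in K'\otimes_{\Q_p}A$ with $K'/K_1$ finite,
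and a small linear correction gives $\lambda'(i)=\lambda_i$. Now
$\Phi_{\lambda'}$ is $G_{K'}$-equivariant, so its kernel is a continuous
representation $G_{K'}\to\GL_2(A)$. At every point $y$ of $\Sp A$, surjectivity
gives $H^1(\cV_{\lambda'(y)})=0$. So $D(\lambda'(y))$ is admissible, and the
fibre at $y$ is the corresponding crystalline representation. After enlarging
$K'$, the image of $G_{K'}$ lies in $1+pM_2(A^\circ)$. We obtain a map from the
connected space $\Sp A$ to a crystalline deformation space of the trivial
representation, joining $D(\lambda_0)$ to $D(\lambda_1)$.
\end{proof}

We turn to the trianguline variety. Let $\mathcal{T}$ be the space of
characters of $K^\times$. Write $z^j=\prod\tau^{j_\tau}$, and let $|z|$ be the
normalised absolute value, so that $\varepsilon=|z|\prod\tau$. Let $\cR$ be the
Robba ring, with $t_\tau\cR\cong\cR(\tau)$. We use the cohomology of
$(\varphi,\Gamma)$-modules as in \cite{KPX}: it is perfect, commutes with base
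change, and satisfies Tate duality and the Euler characteristic formula.
Moreover $H^2(\cR(\eta))\neq0$ only if $\eta=z^j\varepsilon$ with $j\geq0$.

Let $U_\tri\subset\fX\times\mathcal{T}^2$ be the set of
$(r,\delta_1,\delta_2)$ such that $D_{\mathrm{rig}}(r)$ is an extension of
$\cR(\delta_2)$ by $\cR(\delta_1)$, and neither of $(\delta_1/\delta_2)^{\pm1}$
is $z^{-j}$ or $z^j\varepsilon$ with $j\geq0$. Let $X_\tri$ be its reduced
Zariski closure. By \cite[Th\'eor\`eme 2.6]{BHS1}, $X_\tri$ is equidimensional
of dimension $4+3d$, and $U_\tri$ is Zariski open, dense, and smooth over the
space of weights $(\delta_1,\delta_2)|_{\cO_K^\times}$.

Suppose that $r$ is crystalline, with weights $k_{1,\tau}\geq k_{2,\tau}$ and
\emph{gaps} $g_\tau=k_{1,\tau}-k_{2,\tau}$. Let $\alpha,\beta$ be the
eigenvalues of the linearised Frobenius, and put
\[
B(r)=E[T]/((T-\alpha)(T-\beta)),\qquad\delta_1=z^{k_1}\unr(T),\qquad
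\delta_2=\delta_1^{-1}\det r.
\]
This embeds $\Sp B(r)$ in $\fX\times\mathcal{T}^2$. We call its points the
\emph{refinements} of $r$. For generic $\alpha/\beta$, the local geometry at
such points is studied in \cite{BHS3,Wu}.

\begin{prop}\label{tri}
Suppose that all the gaps of $r$ are even, and let $x$ be a refinement of $r$.
\begin{enumerate}
\item $\Sp B(r)$ is a closed subspace of $X_\tri$.
\item The completed local ring of $X_\tri$ at $x$ is a Cohen--Macaulay domain.
\item There is a crystalline component $C\subset\fX$, with positive even gaps,
each point of which has a refinement on the irreducible component of $X_\tri$
through $x$.
\end{enumerate}
\end{prop}
\begin{proof}
By $(*)$, $x$ is a limit of refinements with generic Frobenius eigenvalues and
with filtration transverse to the eigenlines. These lie in $U_\tri$, so
$x\in X_\tri$. Write $x=(r,\delta_1,\delta_2)$ with
$\delta_1=z^{k_1}\unr(\alpha)$, and put $D=D_{\mathrm{rig}}(r)$ and
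$I=\{\tau:g_\tau>0\}$. We note that
\begin{itemize}
\item[$(\dagger)$] if $|I|=d$, then $D$ is not of the form
$\cR(\eta_1)\oplus\cR(\eta_2)$ with $\eta_1/\eta_2=z^g|z|$.
\end{itemize}
Indeed, the $\eta_i$ would be unitary, whereas the value of $z^g|z|$ at $p$ has
valuation $\sum g_\tau-d>0$.

By the parity of the weights $\Hom(r,r(1))=0$, so $\fX$ is smooth of dimension
$4+4d$ at $r$. Let $\cD$ be the universal family
$D_{\mathrm{rig}}(r')(\delta'^{-1})$ near $(r,\delta_1)\in\fX\times\mathcal{T}$.
Consider the subspace on which $0$ is a $\tau$-Sen weight of $\cD$ for all
$\tau\in I$, and let $R$ be its completed local ring. Since $0$ is a simple
weight at $x$, the ring $R$ is regular of dimension $(4+4d)+(1+d)-|I|$.

Put $t_I=\prod_{\tau\in I}t_\tau$. We claim that
$H^2(\cD_x)=H^2(t_I\cD_x)=0$. These groups are dual to
\[
\Hom(D,\cR(\delta_1\varepsilon))\quad\text{and}\quad
\Hom\bigl(D,\cR(\delta_1|z|\textstyle\prod_{\tau\notin I}\tau)\bigr).
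\]
The image of a non-zero map has weights at least those of its target, and at
most $k_1$. This disposes of the first group. For the second, it forces $|I|=d$
and the map to be surjective. The quotient then has all the larger weights and
a Frobenius eigenvalue different from $\alpha$. The corresponding eigenline
splits $D$, contradicting $(\dagger)$.

So the cohomology of $\cD$ over $R$ is computed by a complex $R^a\to R^{a+2d}$
whose differential vanishes at $x$. Here $a\in\{1,2\}$ is the dimension of the
$\alpha$-eigenspace. For $\tau\in I$, the weight zero part of the Sen module
shows that $\cD/t_\tau$ has cohomology $R\oplus R[-1]$. The resulting map
$H^1(\cD)\to R^I$ is surjective by the claim. The differential therefore
factors through a direct summand, as a map
\[
\partial:R^a\to R^b,\qquad b=a+2d-|I|.
\]
The fibre of $R^b$ at $x$ is
$O=\ker\bigl(H^1(\cD_x)\to\bigoplus_{\tau\in I}H^1(\cD_x/t_\tau)\bigr)$. Let
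$Z\subset\operatorname{Spec}R$ be cut out by the $a\times a$ minors of
$\partial$, and let $\widetilde Z\subset\PP^{a-1}_R$ be the scheme of lines
killed by $\partial$.

\begin{lemma}
$\widetilde Z$ is regular and irreducible, of dimension $4+3d$.
\end{lemma}
\begin{proof}
A closed point is given by a non-zero map $u:\cR(\delta_1)\to D$. The
obstruction to lifting $u$ defines a map from the tangent space of $R$ to $O$.
It suffices to show that this map is surjective. For then $\widetilde Z$ is
regular of dimension $\dim R+(a-1)-b=4+3d$, and it is connected because its
closed fibre is $\PP^{a-1}$.

Let $\cR(\eta_1)$ be the saturation of the image of $u$, let $\cR(\eta_2)$ be
the quotient, and let $\mathfrak b\subset\ad D$ be the stabiliser of
$\cR(\eta_1)$. Let $J\subset I$ be the set of $\tau\in I$ at which $\eta_1$ has
the smaller weight, and put $t_u=\prod_{\tau\in J}t_\tau^{g_\tau}$. The
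obstruction map is induced by $(\xi,c)\mapsto\xi u-cu$, which fits into an
exact sequence
\[
0\to\mathfrak b\to\ad D\oplus\cR\to t_u\cD_x\to0.
\]

We check that $H^2(\mathfrak b)=0$. Put $\eta=\eta_1/\eta_2$. As $\mathfrak b$
is an extension of $\cR^2$ by $\cR(\eta)$, we may assume that
$H^2(\cR(\eta))\ne0$. Then $|I|=d$, $J=\emptyset$ and $\eta=z^g|z|$. By
$(\dagger)$, the class of $D$ in $H^1(\cR(\eta))$ is non-zero. The inclusion
$\cR(\eta)\subset\cR(\varepsilon)$ induces isomorphisms on cohomology, since
the Sen weights of the quotient are non-zero. By Tate duality, cup product with
the class of $D$ maps $H^1(\cR)$ onto $H^2(\cR(\eta))$. Hence
$H^2(\mathfrak b)=0$ in this case too.

For $0<j<g_\tau$, the Sen weights of $t_\tau^j\cD_x/t_\tau^{j+1}\cD_x$ are
non-zero. So $H^1(\cD_x/t_u)=\bigoplus_{\tau\in J}H^1(\cD_x/t_\tau)$, and any
$o\in O$ lifts to $H^1(t_u\cD_x)$. It then lifts to $H^1(\ad D\oplus\cR)$, that
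is, to a first order deformation of $(r,\delta_1)$.

It remains to impose the Sen conditions. At $\tau\in I\setminus J$ they are
automatic, because $u\bmod t_\tau$ is non-zero and lifts to an invariant of the
deformation. If $J\neq\emptyset$, then $H^1(\mathfrak b)\to H^1(\cR^2)$ is
surjective. Adding a class from $H^1(\mathfrak b)$, we can thus vary the weights
of $\eta_2$ freely while fixing $\delta_1$ and $o$. This achieves the
conditions at $\tau\in J$.
\end{proof}

By \cite{EN}, $Z$ has codimension at most $b-a+1$, and it is Cohen--Macaulay
if equality holds. The bound reads $\dim Z\geq4+3d$. As $\widetilde Z\to Z$ is
surjective, $Z$ is irreducible and equality holds. The generic fibre of this
map is then a point, so $\partial$ has generic rank $a-1$ on $Z$ and the map is
birational. Thus $Z$ is Cohen--Macaulay and generically reduced, hence
integral.

On $X_\tri$ we have $\delta_1\delta_2=\det r$, so we may regard $X_\tri$ as a
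subspace of $\fX\times\mathcal{T}$. The Sen conditions and the minors are
defined near $x$ and vanish on $U_\tri$, hence on $X_\tri$. So the completion of
$X_\tri$ at $x$ is a closed subscheme of $Z$ of the same dimension, and
therefore equals $Z$. This proves (2).

For (1), only the case $\alpha=\beta$ remains. Here $B(r)$ is the ring of dual
numbers, and we must check that the minors vanish on it. If $a=2$, they lie in
the square of the maximal ideal. If $a=1$, then Frobenius is a Jordan block,
which has a primitive eigenvector over $B(r)$ with eigenvalue $T$. So
$\partial$ vanishes on $B(r)$.

For (3), start from one of the crystalline points of $U_\tri$ near $x$. By
smoothness over weight space, we can move it slightly to a point $x'\in U_\tri$
of algebraic weight with positive even gaps. Then $x'$ is a refinement of a
crystalline representation, because $H^1_f$ and $H^1$ of
$\cR(\delta'_1/\delta'_2)$ both have dimension $d$. Let $C$ be its crystalline
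component. The refinements of points of $C$ form a finite flat double cover of
$C$, whose points lie in $X_\tri$. An irreducible component of this cover through
$x'$ surjects onto $C$. It lies in the unique component of $X_\tri$ through
$x'$, which is the component through $x$.
\end{proof}

\section{Gluing}\label{gluing}
Let $F$ be totally real, with $F_p=F\otimes\Q_p$ and $\cO_p=\prod_{v|p}\cO_v$.
For $v|p$, let $\Sigma_v$ be the set of embeddings $F_v\to\C_p$, let
$d_v=|\Sigma_v|$, and let $k_v$ be the residue field, of order $q_v$. Fix
uniformisers $\varpi=(\varpi_v)_v$. Put $K_0=\GL_2(\cO_p)$, and let
$\mathrm{Iw}$ be the subgroup of matrices which are upper triangular modulo
$\varpi$.

Fix a sufficiently divisible tame level $N$, a paritious weight and a
nebentypus. Let $Y$ be the good reduction locus of the Hilbert modular variety
of level $N$, viewed as a Berkovich space over $\C_p$. It has a finite \'etale
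cover which carries a universal abelian scheme $A$. This cover has a smooth
formal model with dense ordinary locus, namely the Pappas--Rapoport model
\cite{RX}.

Let $Y_\infty$ be the limit over all levels at $p$. It is compact, and carries
the Hodge--Tate period map \cite{Sch,BHW}
\[
\pi=(z_\tau):Y_\infty\to\prod_{v|p}(\PP^1)^{\Sigma_v}.
\]
We normalise actions so that $\pi$ is equivariant for $\GL_2(F_p)$ acting on the
left by M\"obius transformations. By \cite[Theorem B]{SW}, $A[v^\infty]$ is
ordinary exactly when $(z_\tau)_{\tau\in\Sigma_v}$ lies in the diagonally
embedded $\PP^1(F_v)$. If an open set $W$ is stable under a compact open
subgroup $K_p$, then a \emph{$K_p$-invariant form on $W$} means a section of our
automorphic line bundle on $\pi^{-1}(W)/K_p$.

An overconvergent form is thus a $K_0$-invariant form on a neighbourhood of
$\PP^1(F_p)$ which extends over the cusps. Equivalently, through the canonical
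subgroup, it is an $\mathrm{Iw}$-invariant form near
$\prod_v(\PP^1(F_v)\setminus\cO_v)$ extending over the cusps. Up to non-zero
constants, the usual operators $U=\prod U_v$ and $V=\prod V_v$ are
\[
U=\sum_{a\in\cO_p/\varpi}\begin{pmatrix}\varpi&a\\0&1\end{pmatrix},\qquad
V=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix}^{-1}.
\]
Here $U$ acts in the second description, and $V$ maps the first to the second.
A form has \emph{finite slope} if it lies in a finite-dimensional $U$-stable
space on which $U$ is invertible. Criteria of the following shape go back to
\cite{BT,Kas,PS}, and the use of $\pi$ for analytic continuation follows
\cite{BP}.

\begin{thm}\label{glue}
Suppose that $q_v>2d_v+1$ for all $v|p$. If $f$ is an overconvergent form and
$Vf$ has finite slope, then $f$ is classical of level $N$.
\end{thm}
\begin{proof}
For small $\epsilon>0$, let $\cN$ be the set of $z$ such that, for each $v$,
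some $c\in\varpi_v\cO_v$ satisfies $|z_\tau^{-1}-\tau(c)|<\epsilon$ for all
$\tau\in\Sigma_v$. Put
\[
\cN_n=\{z:(z-a)/\varpi^n\in\cN\text{ for all }a\in\cO_p\}.
\]
These are increasing $\mathrm{Iw}$-stable open sets. Their union contains every
$z$ such that $z_\tau\notin\tau(\cO_v)$ for all $v$ and $\tau\in\Sigma_v$. By
finite-dimensionality, we can choose $\epsilon$ so that all the $U^{-n}Vf$ are
defined on $\cN$ and the relations between them hold there. The forms
$U^n(U^{-n}Vf)$ on the $\cN_n$ are then compatible, and extend $Vf$ to the
union.

For $i=(i_v)\in\prod_v\PP^1(k_v)$, let $W_i$ be the set of $z$ such that no
$z_\tau$ is the image under $\tau$ of a point of $\PP^1(F_v)$ reducing to
$i_v$. Translating the extension of $Vf$ by $\operatorname{diag}(\varpi,1)$
gives a form $f_0$ on $W_0$, invariant under the stabiliser of $0$ in $K_0$.
Its $K_0$-translates are forms $f_i$ on $W_i$. Each $f_i$ agrees with $f$ near
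$W_i\cap\PP^1(F_p)$.

All the $f_i$ live on open subsets of the cover $Y_1\to Y$ of full level
$\varpi$. For $y\in Y_1$, let $S_v(y)\subset\PP^1(k_v)$ consist of the
reductions of those $c\in\PP^1(F_v)$ with $\tau(c)=z_\tau(y)$ for some
$\tau\in\Sigma_v$. Then $|S_v(y)|\leq d_v$, and $f_i$ is defined at $y$ exactly
when $i_v\notin S_v(y)$ for all $v$. By the identity theorem, the locus where
$f_i$ and $f_j$ have the same germ is open and closed in their common domain.

Call a set $\prod_v(\PP^1(k_v)\setminus T_v)$ with $|T_v|\leq d_v+1$ a
\emph{box}. We will show that near each point of $Y_1$, the $f_i$ indexed by
some box are defined and equal. This implies the theorem. Indeed, any two
boxes meet, as $q_v+1>2(d_v+1)$. So the common values glue to a form on $Y_1$,
which is $K_0$-invariant because $K_0$ permutes the boxes. It agrees with $f$
near the ordinary locus, so it extends over the cusps, and is classical by
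GAGA. We need the following lemma.

\begin{lemma}\label{sen}
Consider an open unit disc in the moduli space, on which each partial
Kodaira--Spencer map $\omega_\tau^2\to\Omega^1$ is non-zero. Let $y$ be its
Gauss point of radius $s\in(0,1)$. If $z_\tau\in\tau(\PP^1(F_v))$ for one
$\tau\in\Sigma_v$ at a point above $y$, then $A_y[v^\infty]$ is ordinary.
\end{lemma}
\begin{proof}
Let $H$ be the completed residue field at $y$, let $C$ be a completed algebraic
closure of $H$, and let $T$ be the coordinate on the disc. The natural map
\[
\Omega^1\otimes H\to H^1(G_H,C(1))
\]
sends $dT/T$ to the Kummer class of $T$. It is injective. To see this, let
$H_\infty$ be the completion of $H(T^{1/p^\infty})$. Inflation from $H_\infty$
is injective by the Ax--Sen--Tate theorem. The $T^e$ with
$e\in\mathbb{Z}[1/p]\cap[0,1)$ form an orthogonal basis of $H_\infty$ over $H$.
So there is a continuous equivariant projection $H_\infty\to H$, and no non-zero
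$H$-multiple of the Kummer cocycle is a coboundary.

The class of the relative Hodge--Tate sequence of $A$ is, up to sign, the image
of the Kodaira--Spencer map; this is the computation of the geometric Sen
operator in \cite{RC}. Hence, for every $\tau'\in\Sigma_v$, the Hodge--Tate line
in $V_v(A)\otimes_{\tau'}C$ has no $G_H$-stable complement.

By hypothesis, the Hodge--Tate line at $\tau$ is $\ell\otimes_\tau C$ for an
$F_v$-line $\ell\subset V_v(A)$. So $\ell$ is $G_H$-stable. It follows that
$\ell\otimes_{\tau'}C$ is the Hodge--Tate line for every $\tau'\in\Sigma_v$, and
so $A_y[v^\infty]$ is ordinary.
\end{proof}

Now let $y\in Y_1(\C_p)$. Choose \'etale coordinates on the smooth formal model,
centred at a lift of the image of $y$ in $Y$. Take a line through the origin
whose direction avoids the hyperplanes cut out by the partial Kodaira--Spencer
maps, and whose reduction is not a zero of the leading form of the Hasse
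invariant. The Gauss points of radius $s\in[0,1]$ on this line give a path in
$Y$ which ends at an ordinary point. As $Y$ is the quotient of $Y_1$ by a finite
group, it lifts to a path $\gamma$ in $Y_1$ starting at $y$.

The reduction of $A$ is constant along $\gamma([0,1))$. If $A_y[v^\infty]$ is
ordinary, then $S_v(\gamma(s))$ is a single element, which is constant by
continuity. If not, Lemma \ref{sen} gives $S_v(\gamma(s))=\emptyset$ for
$0<s<1$. So every $f_i$ defined at $y$ is defined along $\gamma([0,1))$.

Write $S_v(\gamma(1))=\{j_v\}$, and take $T_v=S_v(y)\cup\{j_v\}$. The $f_i$
indexed by this box all equal $f$ near $\gamma(1)$. They therefore have the
same germ all along $\gamma$, and in particular at $y$.

Finally, let $y\in Y_1$ be arbitrary. On some neighbourhood of $y$, the $f_i$
defined at $y$ remain defined, and the equalities between their germs do not
change. Choose a $\C_p$-point $y'$ in this neighbourhood. Then
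$S_v(y')\subset S_v(y)$, and we may take $T_v=S_v(y)\cup\{j_v\}$ with the $j_v$
found for $y'$.
\end{proof}

\section{Modularity lifting theorems}
We begin with some facts about $q$-expansions. Let $\chi$ be a totally odd
finite order character of $G_F$, unramified above $p$. We consider cusp forms
with nebentypus $\chi$ and odd weights $k_\tau=2h_\tau+1$, normalised so that
their Galois representations have determinant $\chi$ and Hodge--Tate weights
$\pm h_\tau$.

An overconvergent cusp form $f$ is determined by its $p$-adic $q$-expansion.
Following \cite{Hid}, we view this as a function $y\mapsto a(f,y)$ on the finite
ideles, supported on the integral ones. We scale $U$ and $V$ so that
\[
a(Uf,y)=a(f,\varpi y),\qquad a(Vf,y)=a(f,\varpi^{-1}y).
\]
We identify the weight with the character $z^h$ of $\cO_p^\times$. By
\cite{AIP}, over a small enough neighbourhood of any weight, the
overconvergent cusp forms with a given bound on the slope are the fibres of a
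finite free module. This module has a $q$-expansion map compatible with
specialisation.

Let $S$ be a finite set of finite places containing those above $p$. Given a
representation $\rho'$ unramified outside $S$ and a character $\delta$ of
$F_p^\times$, define for integral $y$
\[
\Psi(\rho',\delta)(y)=\delta(y_p)\prod_{v\in S,\,v\nmid p}1_{\cO_v^\times}(y_v)
\prod_{v\notin S}\tr\operatorname{Sym}^{v(y)}\rho'(\Frob_v).
\]
Suppose that $\rho'$ is crystalline and modular of regular weight, with
determinant $\chi$, and that each $\delta_v$ is the first character of a
refinement. By local--global compatibility, $\Psi(\rho',\delta)$ is then the
$q$-expansion of a $p$-stabilisation of the newform, with its Euler factors at
the other places of $S$ removed. Its tame level divides an integer $N$ depending
only on $S$ and the residual representation, since Swan conductors are unchanged
by reduction.

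\begin{thm}\label{main}
Let $p\geq7$, let $F$ be totally real, and let
$\rho:G_F\to\GL_2(\overline{\Q}_p)$ be continuous and unramified almost
everywhere. Assume the following.
\begin{enumerate}
\item $\rho$ is potentially crystalline above $p$, with equal
$\tau$-Hodge--Tate weights for some $\tau$.
\item $\rhobar$ is modular.
\item $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible.
\end{enumerate}
Then $\rho$ is modular, of weight $(k_\tau)$ with $k_\tau-1$ the gap at $\tau$.
\end{thm}
\begin{proof}
As $F$ is totally real, $\det\rho$ is a finite order character times a power of
$\varepsilon$, and this power is even by (1). After a Tate twist,
$\chi=\det\rho$ has finite order and the Hodge--Tate weights are $\pm h_\tau$.
In particular all gaps are even. By (2), $\chi$ is totally odd.

Let $S$ consist of the places above $p$ and those where $\rho$ ramifies. Choose
a CM quadratic extension $L/F$ which is split at $S$ and is not contained in the
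field cut out by $\rhobar$ and $\zeta_p$. Choose a de Rham character $\psi$ of
$G_L$ with $\psi\psi^c=(\chi\varepsilon)^{-1}$ \cite[Lemma A.2.5]{BLGGT}.

We may replace $F$ by a solvable totally real extension linearly disjoint from
the compositum of these fields. Indeed, the usual descent argument applies in
all weights, because the Galois representations exist in all weights
\cite{Jar}. Prescribing the completions of the extension
\cite[Lemma 4.1.2]{CHT}, we can arrange that:
\begin{itemize}
\item[(a)] $\rho$ and $\psi$ are crystalline above $p$, and $\psi$ is unramified
elsewhere;
\item[(b)] $q_v>2d_v+1$ for all $v|p$;
\item[(c)] $[F:\Q]$ is even, $L/F$ is unramified at all finite places,
$\zeta_p\notin L$, and $\rhobar|_{G_{L(\zeta_p)}}$ is irreducible;
\item[(d)] $\rhobar$ has a modular lift which is potentially Barsotti--Tate
above $p$.
\end{itemize}
For (b), note that an unramified extension of degree $m$ replaces $(q_v,d_v)$
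by $(q_v^m,md_v)$. Condition (d) is standard; see \cite[\S\S3.1, 3.5]{Kis09}.

Put $B=\bigotimes_{v|p}B(\rho|_{G_{F_v}})$, and let
$\delta=\prod_vz^h\unr(T_v):F_p^\times\to B^\times$. Let $\ell:B\to E$ be the
tensor product of the linear forms given by $1\mapsto0$ and $T_v\mapsto1$. By
Lemma \ref{oc} below, $\ell\circ\Psi(\rho,\delta)$ is the $q$-expansion of a
finite slope overconvergent cusp form $g$ of weight $(2h_\tau+1)$.

By construction $a(g,\varpi)\neq0$, and $a(g,y)=0$ whenever $y_v$ is a unit for
some $v|p$. So $f=Ug$ is non-zero and $Vf=g$. By (b) and Theorem \ref{glue},
$f$ is classical. Its $q$-expansion shows that $T_vf=\tr\rho(\Frob_v)f$ for
almost all $v$, where $T_v$ now denotes the Hecke operator. Hence $\rho$ is
modular.
\end{proof}

\begin{lemma}\label{oc}
In the situation of the preceding proof, let $\ell:B\to E$ be any linear form.
Then $\ell\circ\Psi(\rho,\delta)$ is the $q$-expansion of a finite slope
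overconvergent cusp form of weight $(2h_\tau+1)$, level $N$ and nebentypus
$\chi$.
\end{lemma}
\begin{proof}
Put $r=\rho|_{G_L}\otimes\psi$, so that $r^c\cong r^\vee\otimes\varepsilon^{-1}$.
For each $v\in S$ we fix a place of $L$ above $v$. By (c) and $p\geq7$, the group
$\rbar(G_{L(\zeta_p)})$ is adequate. By (d) and Proposition \ref{pd}, $\rbar$ is
potentially diagonalisably automorphic. So Proposition \ref{pd} and
\cite[Theorem 4.4.1]{BLGGT} give the following.
\begin{itemize}
\item[$(\ddagger)$] Choose a crystalline component of regular weight at each
$v|p$, and a component of the framed deformation space $\fX_v$ at every other
$v\in S$. Then $\rbar$ has a conjugate self-dual automorphic lift, unramified
outside $S$, which lies on these components.
\end{itemize}

Take the definite unitary group in two variables for $L/F$ which is quasi-split
at all finite places. Choose its tame level to be hyperspecial outside $S$, and
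so small at $S$ that it is neat and all the lifts in $(\ddagger)$ occur. We use
the following results from \cite[\S\S3--4]{BHS1}, \cite[\S3]{BHS2} and
\cite[\S5.1]{BHS3}.

The eigenvariety $\cE$ of $\rbar$ is a space of triples
$(r',\delta_1',\delta_2')$, where we normalise the characters as trianguline
parameters. It is reduced, and is the schematic support of a coherent sheaf
$\cM$. Locally, each of its components is finite and surjective over weight
space. Patching gives a ring $R_\infty$ and a space $\cE_\infty$, which is a
union of irreducible components of
\[
\mathfrak P=\prod_{v|p}X_{\tri,v}\times\prod_{v\in S,\,v\nmid p}\fX_v
\times(\text{an open polydisc}).
\]
The space $\cE_\infty$ is the support of a Cohen--Macaulay sheaf $\cM_\infty$.
There is an ideal $\mathfrak a\subset R_\infty$ with
$\cM_\infty/\mathfrak a=\cM$, generated by $\dim\cE_\infty-\dim\cE$ elements.
The global deformation ring is a quotient of $R_\infty/\mathfrak a$.

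By Proposition \ref{tri}(1), $r$ and $\delta\psi$ define an embedding
$\Sp B\to\mathfrak P$ on which $\mathfrak a$ vanishes. We claim that it factors
through $\cE$. Let $x$ be a point of $\Sp B$.

An irreducible component of $\mathfrak P$ through $x$ is a product of components
of the factors. Apply $(\ddagger)$ with these components away from $p$, and
with the crystalline components of Proposition \ref{tri}(3) above $p$. With
suitable refinements, the resulting lift is a classical point of $\cE$ on the
given component. At this point $\mathfrak P$ is locally irreducible, by
Proposition \ref{tri}(2) and \cite[Lemma 1.3.2]{BLGGT}. So the component lies
in $\cE_\infty$, and $\cE_\infty=\mathfrak P$ near $x$.

For $v\nmid p$, the space $\fX_v$ is a reduced local complete intersection
\cite{Sho}. By Proposition \ref{tri}(2), $\cE_\infty$ is therefore
Cohen--Macaulay near $x$. So is the subspace $\cE'$ cut out by $\mathfrak a$,
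whose reduced subspace is $\cE$. Choose an affinoid neighbourhood
$\mathcal{U}\subset\cE'$ of $x$ which is finite over a polydisc $\mathcal{W}$ in
weight space, and on which the slopes are constant. Being Cohen--Macaulay,
$\mathcal{U}$ is flat over $\mathcal{W}$.

Call a point of $\mathcal{W}$ \emph{good} if it is algebraic, has sufficiently
large gaps, and has exponents congruent to those of $x$ modulo
$2\prod_v(q_v-1)$. Good weights are Zariski dense. As the slopes are bounded,
the points above them are classical, crystalline and non-critical, and map to
each $U_{\tri,v}$. At such points $\cE_\infty$ is smooth, so $\cM_\infty$ is
locally free and $\cE'=\cE$. Thus $\mathcal{U}$ is generically reduced, hence
reduced. This proves the claim.

We now return to $\GL_2$ over $F$. Let $r'$ be the universal deformation, and
let $\xi$ be the residually trivial square root of $\det r'/\det r$. Then
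$r'\otimes(\xi\psi)^{-1}$ has determinant $\chi$ and is isomorphic to its
conjugate. As $p$ is odd and $\rhobar|_{G_L}$ is irreducible, it extends uniquely
to a deformation $\rho'$ of $\rhobar$, again of determinant $\chi$. On
$\mathcal{U}$, put $\delta'=\delta'_1(\xi\psi)^{-1}$. The pair $(\rho',\delta')$
restricts to $(\rho,\delta)$ on the local factor $B_x$ of $B$.

The character $\delta'|_{\cO_p^\times}$ depends only on the image in
$\mathcal{W}$. It therefore maps $\mathcal{W}$ to the weight space for Hilbert
modular forms. Above a good weight $\xi$ is crystalline, so $\rho'$ is
crystalline, and it is modular by quadratic descent. At these points
$\Psi(\rho',\delta')$ is the $q$-expansion of a cusp form of tame level $N$ and
constant slope.

Shrink $\mathcal{W}$, and let $M$ be the pullback to $\mathcal{W}$ of the free
module of cusp forms of at most this slope. We may assume that $\ell$ factors
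through $B_x$. Since $\Sp B_x$ lies in the fibre of $\mathcal{U}$ over the weight
$\kappa$ of $x$, flatness lets us lift $\ell$ to an $\cO(\mathcal{W})$-linear
map $\tilde\ell:\cO(\mathcal{U})\to\cO(\mathcal{W})$. Put
$\Theta=\tilde\ell\circ\Psi(\rho',\delta')$. At a good weight over which
$\mathcal{U}$ is \'etale, $\Theta$ specialises to a linear combination of the
$q$-expansions just described, so it comes from the fibre of $M$. These weights
are Zariski dense.

The $q$-expansion map is injective on the fibre of $M$ at $\kappa$. After
shrinking $\mathcal{W}$ again, finitely many coefficients $a(\cdot,y_j)$ thus
give a system of coordinates on $M$. Let $G\in M$ have coordinates
$\Theta(y_j)$. Its $q$-expansion agrees with $\Theta$ at a Zariski dense set of
weights, hence everywhere. The specialisation of $G$ at $\kappa$ is the required
form.
\end{proof}

\begin{cor}\label{pot}
Let $\rho$ be as in Theorem \ref{main}, but assume only that it is totally odd
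in place of \textup{(2)}. Then $\rho$ becomes modular over a finite totally real
Galois extension of $F$.
\end{cor}
\begin{proof}
By Taylor's potential modularity theorem, in the form given in \cite{Sno},
$\rhobar$ becomes modular over such an extension, which can be taken linearly
disjoint from the field cut out by $\rhobar$ and $\zeta_p$. Apply Theorem
\ref{main} over this extension.
\end{proof}

\end{document}
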